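\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{corollary}[lemma]{{\sc Corollary}}
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{{\sc Remark}}
\newtheorem{definition}[lemma]{{\sc Definition}}
\numberwithin{equation}{section}

\def\Gg{{\mathfrak g}}\def\Gh{{\mathfrak h}}\def\Gq{{\mathfrak q}}
\def\Gc{{\mathfrak c}}\def\Gm{{\mathfrak m}}\def\GH{{\mathfrak H}}
\def\BC{{\mathbb C}}\def\BP{{\mathbb P}}\def\BQ{{\mathbb Q}}
\def\BR{{\mathbb R}}\def\BZ{{\mathbb Z}}\def\BJ{{\mathbf J}}
\def\CB{{\mathcal B}}\def\DD{{\mathcal D}}\def\CE{{\mathcal E}}
\def\CF{{\mathcal F}}\def\CG{{\mathcal G}}\def\CH{{\mathcal H}}
\def\CK{{\mathcal K}}\def\CL{{\mathcal L}}\def\CN{{\mathcal N}}
\def\CO{{\mathcal O}}\def\CQ{{\mathcal Q}}\def\CS{{\mathcal S}}
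\def\CV{{\mathcal V}}\def\CX{{\mathcal X}}\def\CY{{\mathcal Y}}
\def\sR{{\mathsf R}}\def\wU{{\widehat U}}\def\tU{{\widetilde U}}
\def\wD{{\widehat{\mathcal D}}}\def\tW{{\widetilde W}}
\def\CEnd{{\mathcal E}nd}\def\CHom{{\mathcal H}om}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bal}{Bal}\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\add}{add}\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Exotic sheaves and quantum groups]
{Exotic sheaves and modules with arbitrary central character over quantum groups at odd roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all blocks of the De Concini--Kac quantum group at a root of unity of odd order $\ell$ (prime to $3$ in type $G_2$) by exotic sheaves for the centralizer of the semisimple part of the Frobenius central character. This gives the dimensions of all irreducible modules. It also gives Lusztig's multiplicity formula for every central character; Tanisaki proved that formula for regular unipotent blocks and prime powers $\ell$.
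\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Let $G$ be a connected, simply connected, semisimple complex algebraic group with Lie algebra $\Gg$. Fix a maximal torus $H$ and a Borel subgroup $B\supset H$. We write $\Delta$ for the root system, $\Delta^+$ for the roots of $B$, $W$ for the Weyl group and $\Lambda$ for the weight lattice, and we set $N=|\Delta^+|$. The character of $H$ attached to $\lambda\in\Lambda$ is $\theta_\lambda$. The invariant form is scaled so that the short roots of each simple factor have square length $2$.

Let $\zeta$ be a primitive $\ell$-th root of unity. Our only hypotheses on $\ell$ are
\begin{itemize}
\item[(l1)] $\ell$ is odd and $\ell\geqq3$,
\item[(l2)] $3\nmid\ell$ when $G$ has a factor of type $G_2$.
\end{itemize}
Let $U=U_\zeta(\Gg)$ be the simply connected De Concini--Kac quantum group. Its center is generated by the Frobenius center $\CO(K)$ and the Harish-Chandra center $\CO(H/W)$. The variety $K$ comes with an \'etale map $\eta:K\to G$. We absorb the $\rho$-shift into the Harish-Chandra isomorphism, so $W$ acts on $H$ in the ordinary way. Set
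\[
\CY=K\times_{H/W}H,\qquad \tU=U\otimes_{\CO(H/W)}\CO(H).
\]
The points of $\CY$ are the pairs $(k,t)$ such that the semisimple part of $\eta(k)$ is conjugate to $t^\ell$. The central characters of $U$ are the pairs $(k,[t])$ with $(k,t)\in\CY$. We denote the corresponding central quotients by $U^k$, $U_{[t]}$, $U^k_{[t]}$. Let $\wU^k_{[t]}$ be the completion of $U$ at $(k,[t])$, and $\wU^k_t$ the completion of $\tU$ at $(k,t)$. We call $t$ regular if its stabilizer $W_t$ is trivial. In that case $\wU^k_t=\wU^k_{[t]}$.

\subsection{}
Lusztig \cite[17.2]{L} conjectured that the composition multiplicities of the projective $U^k$-modules are governed by canonical bases in the equivariant $K$-theory of Springer fibers. Bezrukavnikov and Mirkovi\'c \cite{BM} constructed these bases from exotic sheaves, and settled the parallel conjecture for Lie algebras in large characteristic.

For quantum groups, localization at roots of unity was developed by Backelin and Kremnizer \cite{BK} and by Tanisaki \cite{T1}, \cite{T3}. In \cite[Theorems 9.2 and 10.4]{T} Tanisaki proved that $\modu(\wU^k_{[t]})$ is a category of exotic sheaves, and deduced Lusztig's formula, under three further assumptions:
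\begin{itemize}
\item[(p)] $\ell$ is a prime power, prime to the order of the center of $G$;
\item[(u)] $\eta(k)$ is unipotent;
\item[(r)] $t$ is regular.
\end{itemize}
Conditions (u) and (r) force $\ell$ to be at least the Coxeter number. He removed the prime power condition in type $A$ in \cite{TK}. The theorem of De Concini and Kac \cite{DK2} extends the result to those $k$ for which the semisimple part of $\eta(k)$ has a Levi subgroup as its centralizer. The remaining $k$ and the singular $t$ are left open in \cite{T}.

Later, Situ \cite{Si} related the hybrid quantum category $\CO$ to the noncommutative Springer resolution, building on \cite{T}. Vu \cite{Vu} did the same for the principal block of quantum Harish-Chandra bimodules, and lists localization beyond prime power order as a further problem.

In this paper we remove (p), (u) and (r).

\subsection{}\label{ss:data}
Fix any $(k,t)\in\CY$. Set $h=t^\ell$ and $\dot G=Z_G(h)$. This group is connected and reductive, but it need not be a Levi subgroup. A dot marks the objects attached to $\dot G$ and $\dot B=B\cap\dot G$. In particular $\dot\Lambda$ is the weight lattice of the root system $\dot\Delta$, that is, the Picard group of the flag manifold $\dot\CB$. Dominant regular weights $\nu$ give ample line bundles $\CO(\nu)$.

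The element $\eta(k)$ is conjugate to $hx$ with $x\in\dot B$ unipotent. Let $S$ be the spectrum of the completed local ring of $K$ at $k$. It is the product of the formal neighborhood of $\log x$ in $\dot\Gg$ with a formal polydisc (Section \ref{ss:local}). Let $X\to S$ be the base change of the Grothendieck resolution of $\dot\Gg$. Its closed fiber is the Springer fiber $\dot\CB^x$.

We denote by $\modu^{\rm ex}(\CO_X)$ the category of exotic sheaves on $X$ (Section \ref{ss:exotic}). Let $\{\CL_\sigma\}_{\sigma\in\Theta}$ be its irreducible objects, and $\CE_\sigma$ the projective cover of $\CL_\sigma$. Define a polynomial $d_\sigma$ on $\BR\otimes\dot\Lambda$ by
\[
d_\sigma(\nu)=\chi(X,\CL_\sigma\otimes\CO(-\nu))\qquad(\nu\in\dot\Lambda).
\]
By (l1) and (l2) there is $\lambda\in\dot\Lambda$, unique modulo $\ell\dot\Lambda$, such that
\begin{equation}\label{eq:lambda}
\theta_\alpha(t)=\zeta^{(\alpha,\alpha)\langle\lambda,\alpha^\vee\rangle}\qquad(\alpha\in\dot\Delta).
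\end{equation}
Set $\mu=\lambda/\ell$. Alcoves and facets always refer to the hyperplanes $\langle\,\cdot\,,\alpha^\vee\rangle=n$ with $\alpha\in\dot\Delta$, $n\in\BZ$. After replacing $t$ by a $\dot W$-conjugate, we may choose $\lambda$ so that $\mu$ lies in the closure of the fundamental alcove $A_0$. We do so, and set $\Theta_\mu=\{\sigma\in\Theta\mid d_\sigma(\mu)\ne0\}$.

\begin{theorem}\label{thm:main}
Assume {\rm(l1)}, {\rm(l2)}, and let $(k,t)\in\CY$ be arbitrary.
\begin{itemize}
\item[(i)] The numbers $\ell^Nd_\sigma(\mu)$ are non-negative integers, and
\[
\wU^k_t\cong\End\Bigl(\bigoplus_{\sigma\in\Theta}\CE_\sigma^{\oplus\ell^Nd_\sigma(\mu)}\Bigr)^{\rm op}
\]
as $\Gamma(X,\CO_X)$-algebras. Thus the irreducible $U^k_{[t]}$-modules $L_\sigma$ are indexed by $\sigma\in\Theta_\mu$, and $\dim L_\sigma=\ell^Nd_\sigma(\mu)$.
\item[(ii)] The set $\Theta_\mu$ depends only on the facet containing $\mu$.
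\item[(iii)] If $t$ is regular, then $\Theta_\mu=\Theta$ and
\[
\modu(\wU^k_{[t]})\cong\modu^{\rm ex}(\CO_X).
\]
\end{itemize}
\end{theorem}

\subsection{}\label{ss:mult}
Up to isomorphism $U^k$ depends only on the conjugacy class of $\eta(k)$, by \cite{DKP}. For the multiplicity formula we may therefore assume that $\eta(k)=hx$ and that $H$ contains a maximal torus $C$ of $Z_{\dot G}(x)$. Then $U^k$ is graded by the character group $\Lambda_C$ of $C$. We write $\langle\gamma\rangle$ for the shift which raises degrees by $\gamma$.

Choose $C$-equivariant structures on the $\CE_\sigma$ (see \cite[Section 5]{BM}). Let $n^\gamma_{\tau,\sigma}$ be the multiplicity of the weight $\gamma\in\Lambda_C$ in
\[
\Hom(\CE_\tau,\CE_\sigma)\otimes_{\CO(S)}\BC.
\]
Equivalently, it is the multiplicity of $\CL_\tau\langle\gamma\rangle$ in $\CE_\sigma\otimes^L_{\CO(S)}\BC$. By \cite{BM} these numbers are the values at $v=1$ of the polynomials defined by Lusztig's canonical bases for $(\dot\Gg,\log x)$; see \cite[Section 10.3]{T}.

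\begin{theorem}\label{thm:mult}
The modules $L_\sigma$ $(\sigma\in\Theta_\mu)$ admit $\Lambda_C$-gradings such that their projective covers $E_\sigma$ in the category of graded $U^k$-modules satisfy
\[
[E_\sigma]=\frac1{|W_t|}\sum_{\tau\in\Theta_\mu}\sum_{\gamma\in\Lambda_C}n^\gamma_{\tau,\sigma}\,[L_\tau\langle\ell\gamma\rangle].
\]
\end{theorem}

For $h=1$ and regular $t$ this is Lusztig's conjecture. For general $h$ and regular $t$ it is the formula asked for in the introduction of \cite{T}.

\subsection{}
We mention two consequences. Let $U'$ be the quantum group at $\zeta$ for the simply connected cover of $[\dot G,\dot G]$. Choose $t'$ in the maximal torus of that cover so that \eqref{eq:lambda}, read for the cover, gives the same $\lambda$. Then $t'^\ell$ is central. Choose $k'$ with $\eta(k')=t'^\ell x$.

\begin{corollary}\label{cor:Jordan}
We have $U^k_{[t]}\cong\Mat_{\ell^{N-\dot N}}\bigl((U')^{k'}_{[t']}\bigr)$.
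\end{corollary}

This extends the reduction of \cite{DK2} to centralizers which are not Levi subgroups, where parabolic induction is not available. The second consequence is the derived localization theorem for every regular $t$ (Corollary \ref{cor:loc}). It proves \cite[Conjecture 4.2]{T} for all the roots of unity considered in \cite[Section 5]{T}.

\subsection{}
Our proof does not use quantized flag manifolds. We extend $U$ from the regular locus to an Azumaya algebra on the Grothendieck resolution, and compute its restriction to the projective lines in the Springer fibers. We then show that the projective exotic sheaves are characterized by their degrees on these lines, together with the degrees of their Weyl group transforms (Theorems \ref{thm:tilting} and \ref{thm:exotic}). This characterization involves neither $\ell$ nor $G$.

Several ideas come from earlier work. Building projective objects from $\CO$ by reflection functors is due to \cite{BM}, and dimension polynomials to \cite{BMR}. Restriction to the regular locus is used in a related way in \cite{BR2} and \cite{Vu}. Our degree conditions are modelled on Van den Bergh's tilting bundles for flops \cite{VdB}, and resemble the windows of \cite{SV}, \cite{HS}. Lemma \ref{lem:van} is a geometric form of a fact on Soergel bimodules \cite{So}. Proposition \ref{prop:gen} adapts the maximality of noncommutative crepant resolutions \cite{IW}.

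We do not treat roots of unity of even order, for which the algebra of \cite{LTV} seems to be the right object. Note also that for singular $t$ Theorem \ref{thm:main} describes $U^k_{[t]}$ itself, but describes the completion $\wU^k_{[t]}$ only after the finite free extension to $\wU^k_t$.

\subsection{}
Section 2 collects the known facts on $U$ which we use. Section 3 constructs the Azumaya algebra. Section 4, which is purely geometric, characterizes the projective exotic sheaves. Theorem \ref{thm:main} and its corollaries are proved in Section 5, and Theorem \ref{thm:mult} in Section 6.

We write $\modu$ for finitely generated left modules or coherent sheaves, and $\add M$ for the direct summands of finite sums of copies of $M$. We use two elementary facts repeatedly. On a regular scheme, a reflexive sheaf given outside a closed subset of codimension $\geqq2$ has a unique reflexive extension, and morphisms extend uniquely too. Over a noetherian ring $T$, a finitely generated module $M$ of finite projective dimension with $\Ext^{>0}_T(M,T)=0$ is projective.

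\section{Quantum groups at roots of unity}
\subsection{Center}
Let $\{\alpha_i\}_{i\in I}$ be the simple roots, and set $\zeta_i=\zeta^{(\alpha_i,\alpha_i)/2}$. The algebra $U$ is generated by the group algebra $\bigoplus_{\lambda\in\Lambda}\BC k_\lambda$ and elements $e_i,f_i$ $(i\in I)$, subject to the quantum Serre relations and
\[
k_\lambda e_i=\zeta^{(\lambda,\alpha_i)}e_ik_\lambda,\quad
k_\lambda f_i=\zeta^{-(\lambda,\alpha_i)}f_ik_\lambda,\quad
[e_i,f_j]=\delta_{ij}\frac{k_{\alpha_i}-k_{-\alpha_i}}{\zeta_i-\zeta_i^{-1}}.
\]
The torus $H$ acts on $U$ through the weight grading. Let $e_\beta,f_\beta$ $(\beta\in\Delta^+)$ be Lusztig's root vectors. We use the following results, valid under (l1) and (l2).

\begin{itemize}
\item[(Q1)] (\cite{DK1}, \cite{DKP}, \cite{DP}) The central subalgebra $\CO(K)$ is the polynomial ring in the $e_\beta^\ell,f_\beta^\ell$ over $\bigoplus_\lambda\BC k_{\ell\lambda}$, and $U$ is free of finite rank over it. The map $\eta$ is a finite \'etale covering of a big cell containing $B$. It is $H$-equivariant, where $H$ acts on $G$ through conjugation by $\ell$-th powers. We normalize $\eta$ as in \cite{T}: the subvariety $\eta^{-1}(B)$ is defined by the $e_\beta^\ell$, and on it $k_{2\ell\lambda}$ is the pull-back of the character $\theta_\lambda$ of $B$.
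\item[(Q2)] (\cite[Section 6]{DKP}, \cite{DP}) The Harish-Chandra center is identified with $\CO(H/W)$ so that $\varphi$ acts as $\varphi(t)$ on any vector $v$ with
\begin{equation}\label{eq:hw}
e_iv=0,\qquad k_{2\lambda}v=\zeta^{-(\lambda,2\rho)}\theta_\lambda(t)v .
\end{equation}
The center of $U$ is the coordinate ring of $\CX=K\times_{H/W}H/W$. Here the maps are the Steinberg map composed with $\eta$, and $[t]\mapsto[t^\ell]$.
\item[(Q3)] (\cite[Theorem 5.1]{DKP2}, \cite[Theorem 4.3]{BG}) Over the open subset of $\CX$ where $\eta(k)$ is regular in $G$, the algebra $U$ is Azumaya of rank $\ell^{2N}$.
\item[(Q4)] (\cite[Sections 3--5]{DKP}, \cite{DP}) For $\xi\in\Gg$ there is a derivation of $U$ which kills the Harish-Chandra center, preserves $\CO(K)$, and induces on $K$ the lift through $\eta$ of the conjugation vector field of $\xi$.
\item[(Q5)] (\cite{BG}) $U$ is noetherian of finite global dimension.
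\end{itemize}
Statement (Q4) is the infinitesimal quantum coadjoint action. For the Chevalley generators the derivations are the commutators with the $\ell$-th divided powers, multiplied by units of $\CO(K)$. The others are obtained by taking brackets.

Suppose that $\eta(k)\in B$ has image $t^\ell$ in $H$. Since $\ell$ is odd, $k$ and \eqref{eq:hw} determine the action of every $k_\lambda$ on $v$. The induced $U^k$-module is the baby Verma module $M(k,t)$, of dimension $\ell^N$.

\subsection{Levi subalgebras}
For $J\subset I$ let $P_J\supset B$ be the parabolic subgroup, $L_J\supset H$ its Levi subgroup, and $N_J=|\Delta_J^+|$. Let $U_J$ be generated by the $k_\lambda$ and the $e_j,f_j$ $(j\in J)$. Choose the root vectors from an ordering in which $\Delta^+_J$ comes first.

The group $P_J$ is the attracting set of a cocharacter of $H$. So the equivariance of $\eta$ shows that $\eta^{-1}(P_J)$ is defined by the $e^\ell_\beta$ with $\beta\notin\Delta_J$. It also shows that $K_J=\eta^{-1}(L_J)$ is the spectrum of the Frobenius center of $U_J$, and that
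\begin{equation}\label{eq:KP}
\CO(\eta^{-1}(P_J))=\CO(K_J)[f_\beta^\ell\mid\beta\in\Delta^+\setminus\Delta_J],
\end{equation}
compatibly with the projection $P_J\to L_J$.

We need $U_J$ only for $|J|\leqq1$. In these cases (Q2) and (Q3) hold for $(U_J,L_J)$, with the same normalization \eqref{eq:hw}. This is clear for $J=\emptyset$, and for $|J|=1$ it is the classical computation for $\mathfrak{sl}_2$ (see \cite{DK1}).

\section{Azumaya property}
\subsection{The sheaf $\DD$}
Let $\CB$ be the variety of Borel subgroups of $G$. Each $B'\in\CB$ has a canonical homomorphism onto $H$, obtained by conjugating it to $B$. Let $\widetilde G=\{(B',g)\in\CB\times G\mid g\in B'\}$, and set
\[
\CV=\{(B',k,t)\in\CB\times K\times H\mid \eta(k)\in B'\text{ has image $t^\ell$ in }H\}.
\]
This variety is \'etale over $\widetilde G$. So it is smooth, with trivial canonical bundle. A superscript $\circ$ denotes the open set where $\eta(k)$ is regular. The projective morphism $\CV\to\CY$ restricts to an isomorphism $\CV^\circ\cong\CY^\circ$. The complements of $\CV^\circ$ and $K^\circ$ have codimension $2$ and $3$ respectively.

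By (Q3), $\tU$ defines an Azumaya algebra on $\CV^\circ$. Let $\DD$ be its reflexive extension to $\CV$; it is a coherent $\CO_\CV$-algebra. Since $\CO(H)$ is free over $\CO(H/W)$, the algebra $\tU$ is free over $\CO(K)$. Hence
\begin{equation}\label{eq:H0}
\Gamma(\CV,\DD)=\Gamma(\CY^\circ,\tU)=\tU .
\end{equation}
For $|J|\leqq1$ we define $\CV_J$, $\DD_J$, $\tU_J$ in the same way from $(U_J,L_J)$. The analogue of \eqref{eq:H0} holds for them.

\subsection{Homogeneity}
The Lie algebra $\Gg$ acts by vector fields on $G/P_J\times K\times H$, trivially on the last factor, and on $\CV$. We call a coherent sheaf \emph{liftable} if each of these vector fields lifts to an operator on the sheaf satisfying the Leibniz rule. Such a lift is the same as an isomorphism, over the dual numbers, of the sheaf with its translate. So liftability passes to higher direct images under equivariant maps and to $\mathcal Ext$ sheaves. By (Q4), $\DD$ is liftable.

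Let $\CV(J)$ be the fiber of the smooth morphism $\CV\to G/P_J$ over the base point. It is defined by the condition $B'\subset P_J$.

\begin{lemma}\label{lem:hom}
\begin{itemize}
\item[(i)] Let $\CF$ be a non-zero liftable sheaf on $G/P_J\times K\times H$, supported on $\{(P',k,t)\mid\eta(k)\in P'\}$. Then its support contains a point with $P'=P_J$.
\item[(ii)] The sheaf $\DD|_{\CV(J)}$ is reflexive. If it is locally free at a point, then so is $\DD$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By a leaf we mean a connected component of the inverse image of a $G$-orbit $O\subset G/P_J\times G\times H$. The annihilator of $\CF$ is stable under $\Gg$, so the support is a union of leaves. The part $O'$ of $O$ lying over the big cell is irreducible. Since $\eta$ is finite \'etale onto the big cell, each leaf over $O$ maps onto $O'$. The orbits in question contain a point $(P_J,b,t)$ with $b\in B$, and this point lies in $O'$.

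(ii) Let $z_1,\dots,z_n$ be local coordinates on $G/P_J$ at the base point. Linear combinations of the vector fields from $\Gg$ give liftable vector fields $\partial_a$ on $\CV$, near $\CV(J)$, with $\partial_az_b=\delta_{ab}$. Let $M$ be a completed stalk of $\DD$ or of $\CO_\CV$ at a point of $\CV(J)$. The Taylor expansion
\[
m\mapsto\sum_j\frac{z_1^j}{j!}\,(\partial_1^jm\bmod z_1)
\]
is an isomorphism $M\cong(M/z_1M)[[z_1]]$. The operators $\partial_2,\dots,\partial_n$ descend to $M/z_1M$, so we can repeat this. Thus the completed stalk of $\DD$ is obtained from that of $\DD|_{\CV(J)}$ by a faithfully flat base change. Both assertions follow.
\end{proof}

\subsection{Parabolic induction}
Passing to Levi quotients gives a map $p:\CV(J)\to\CV_J$. By \eqref{eq:KP} it is the projection from a product with an affine space.

\begin{proposition}\label{prop:ind}
For $|J|\leqq1$ we have $\DD|_{\CV(J)}\cong\Mat_{\ell^{N-N_J}}(p^*\DD_J)$. For $J=\emptyset$ this identifies the fiber of $\DD$ at $(B,k,t)$ with $\End_\BC M(k,t)$, compatibly with the maps from $U$.
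\end{proposition}
\begin{proof}
Let $U_J^{\geqq}$ be generated by $U_J$ and all the $e_i$. It maps onto $U_J$ by sending $e_i$ to $0$ for $i\notin J$. Consider the $(U,U_J)$-bimodule $M=U\otimes_{U_J^{\geqq}}U_J$. By the PBW theorem it is free of rank $\ell^{N-N_J}$ as a right module over $U_J[f^\ell_\beta\mid\beta\notin\Delta_J]$. The Frobenius center of $U$ acts on $M$ through \eqref{eq:KP}. By transitivity of the Harish-Chandra projections, the Harish-Chandra center acts through $\CO(H/W)\subset\CO(H/W_J)$. We obtain a homomorphism of $\CO_{\CV(J)}$-algebras
\[
U\otimes_{Z(U)}\CO_{\CV(J)}\longrightarrow
\Mat_{\ell^{N-N_J}}\bigl(U_J\otimes_{Z(U_J)}\CO_{\CV(J)}\bigr).
\]
An element of $P_J$ lying in finitely many Borel subgroups of $G$ has regular image in $L_J$. Hence on $\CV(J)\cap\CV^\circ$ both sides are Azumaya algebras of rank $\ell^{2N}$, and the homomorphism is an isomorphism there.

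By the $G$-equivariance of $\widetilde G\to G/P_J$, the complement of this open set has codimension $2$ in $\CV(J)$. The sheaf $\DD|_{\CV(J)}$ is reflexive by Lemma \ref{lem:hom}(ii), and $p^*\DD_J$ is reflexive because $p$ is flat. So the isomorphism extends as claimed. For $J=\emptyset$ the fibers of $M$ are the baby Verma modules.
\end{proof}

\begin{theorem}\label{thm:Az}
$\DD$ is an Azumaya algebra of rank $\ell^{2N}$ on $\CV$.
\end{theorem}
\begin{proof}
We have $\DD_\emptyset=\CO$. So $\DD$ is locally free along $\CV(\emptyset)$, by Proposition \ref{prop:ind} and Lemma \ref{lem:hom}(ii). Apply Lemma \ref{lem:hom}(i) to the sheaves $\mathcal Ext^j(\DD,\CO_\CV)$ for $j>0$. They vanish, so $\DD$ is locally free everywhere. Its non-Azumaya locus is the zero set of the determinant of $\DD\otimes\DD^{\rm op}\to\CEnd(\DD)$. This divisor misses $\CV^\circ$, so it is empty.
\end{proof}

Under additional conditions on $\ell$ this is \cite[Theorem 6.1]{T1}; see Remark \ref{rem:T}.

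By Proposition \ref{prop:ind}, $\DD_J$ is also Azumaya for $|J|=1$. In particular its restrictions to smooth subvarieties are reflexive. So the proof of that proposition applies to $L_J$ and its Borel subgroup $B\cap L_J$. It describes the fibers of $\DD_J$ over $B\cap L_J$ by baby Verma modules for $U_J$.

\subsection{Restriction to lines}
Let $J=\{i\}$, and let $f:\CV\to G/P_J\times K\times H$ be the projection. Its scheme-theoretic fibers are either finite or projective lines. We call the latter \emph{lines of type $\alpha_i$}. If the fiber over $(P',k,t)$ is a line, then $\eta(k)$ is central in the Levi quotient of $P'$. Hence $\theta_{\alpha_i}(t)=\zeta_i^{2m}$ for a unique $m$ with $0\leqq m<\ell$.

\begin{proposition}\label{prop:line}
For such a line $\Pi$ we have
\[
\DD|_\Pi\cong\Mat_{\ell^{N-1}}\Bigl(\CEnd\bigl(\CO^{\oplus(\ell-m)}\oplus\CO(-1)^{\oplus m}\bigr)\Bigr).
\]
\end{proposition}
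\begin{proof}
We first show that $H^1(\CV_J,\DD_J)=0$. Regard $M=R\Gamma(\CV_J,\DD_J)$ as a complex of $\CO(K_J)$-modules. The trace form identifies $\DD_J$ with its dual, so $M$ is self-dual by Grothendieck duality. Its only cohomology groups are the free module $H^0(M)=\tU_J$ and $H^1(M)$, which is supported in codimension $\geqq3$. The dual of $H^0(M)$ lies in degree $0$, and the dual of $H^1(M)[-1]$ lies in degrees $\geqq2$. Hence the dual of $M$ has no $H^1$, and so $H^1(M)=0$.

Next suppose that $P'=P_J$, and identify $\Pi$ with its image in $\CV_J$. The ideal of $\Pi$ in $\CV_J$ is generated by global functions, and $H^2$ vanishes on coherent sheaves on $\CV_J$. It follows that $H^1(\Pi,\DD_J)=0$ and that $U_J\to H^0(\Pi,\DD_J)$ is surjective. Azumaya algebras on $\BP^1$ are split. So the vanishing of $H^1$ gives
\[
\DD_J|_\Pi\cong\CEnd(\CO^{\oplus(\ell-c)}\oplus\CO(-1)^{\oplus c})
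\quad\text{for some }0\leqq c<\ell .
\]
The fiber of this rank $\ell$ bundle at $B\cap L_J$ is a baby Verma module for $U_J$. If $c=0$, it is irreducible by the surjectivity just noted. If $c>0$, it has a submodule of dimension $\ell-c$, since all global endomorphisms preserve $\CO^{\oplus(\ell-c)}$.

On the other hand this module has the basis $f_i^jv$ $(0\leqq j<\ell)$, on which $k_{\alpha_i}$ has distinct eigenvalues. We have
\[
f_i^\ell v=0,\qquad e_if_i^jv=\pm[j]_{\zeta_i}[m-j]_{\zeta_i}f_i^{j-1}v .
\]
So it is irreducible if $m=0$. If $m>0$, its only proper non-zero submodule has dimension $\ell-m$. Therefore $c=m$, and Proposition \ref{prop:ind} gives the assertion for $P'=P_J$.

Finally let $\Pi$ be arbitrary. The functor $R^1f_*$ commutes with base change, because the fibers have dimension $\leqq1$. By the case already treated and Lemma \ref{lem:hom}(i), $R^1f_*\DD=0$. Hence $\DD|_\Pi$ is the endomorphism algebra of a bundle whose degrees differ by at most one. It is thus determined by the degree of that bundle modulo $\ell^N$. This is a topological invariant of $\DD|_\Pi$, so it is constant along the leaf through $(P',k,t)$. That leaf contains a point with $P'=P_J$.
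\end{proof}

\section{Exotic sheaves}
Only the group $\dot G$ occurs in this section, so we omit the dots. Thus $\Gg$ is reductive, $\Lambda$ is the Picard group of $\CB$, and $e\in\Gg$ is nilpotent.

\subsection{Grothendieck resolution}
Let $S=\Spec\widehat\CO_{\Gg,e}[[z_1,\dots,z_n]]$ with $n\geqq0$. Let $\pi:X\to S$ be the base change of the Grothendieck resolution $\tilde\Gg\to\Gg$. For a simple root $\alpha$, let $Y_\alpha$ be the base change of the partial resolution attached to the minimal parabolic subgroups of type $\alpha$. Let $f_\alpha:X\to Y_\alpha$ be the projection. Set $\sR=\CO(\Gh)$; it maps to $\CO_X$. We recall some standard facts (see for instance \cite{BM}, \cite{BR1}).

The schemes $X$ and $Y_\alpha$ are regular, and $\pi^!\cong L\pi^*$, $f_\alpha^!\cong Lf_\alpha^*$. We have
\begin{equation}\label{eq:push}
R\pi_*\CO_X=\sR\otimes_{\sR^W}\CO_S,\qquad
Rf_{\alpha*}\CO_X=\sR\otimes_{\sR^{s_\alpha}}\CO_{Y_\alpha}.
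\end{equation}
The non-regular locus has codimension $\geqq3$ in $S$, and codimension $\geqq2$ in $X$ and $Y_\alpha$. For the regular loci we have $X^\circ=S^\circ\times_{\Gh/W}\Gh$ and $Y_\alpha^\circ=X^\circ/s_\alpha$.

The scheme $X$ is a divisor of relative degree $2$ in a $\BP^1$-bundle over $Y_\alpha$. So the fiber of $f_\alpha$ over a closed point is finite or is $\BP^1$. In the latter case we call it a \emph{line of type $\alpha$}. Let $\varpi_\alpha$ be the fundamental weight. The Koszul resolution of the divisor shows that
\begin{equation}\label{eq:Koszul}
Rf_{\alpha*}\CO(j\varpi_\alpha)\text{ is a vector bundle of rank $2$ for }j=-1,0,1 .
\end{equation}

The group $W$ acts on $X^\circ$. For a reflexive sheaf $\CF$ on $X$, let $w\CF$ be the reflexive extension of $w_*(\CF|_{X^\circ})$. For any root $\beta$, let $\Xi_\beta\CF$ be the reflexive extension of $q^*q_*(\CF|_{X^\circ})$, where $q:X^\circ\to X^\circ/s_\beta$. Then
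\[
w\Xi_\beta\cong\Xi_{w\beta}w,\qquad s_\beta\Xi_\beta\cong\Xi_\beta\cong\Xi_\beta s_\beta .
\]
Since $q$ is a base change of $\Gh\to\Gh/s_\beta$, the counit gives a complex
\begin{equation}\label{eq:seq}
0\to s_\beta\CF\to\Xi_\beta\CF\to\CF\to0
\end{equation}
which is exact on $X^\circ$.

\subsection{Balanced bundles}
Let $\alpha$ be simple and $a\in\BR$. We say that a vector bundle on $X$ has \emph{$\alpha$-type $a$} if its restriction to each line of type $\alpha$ is a sum of bundles $\CO(j)$ with $|j-a|<1$.

\begin{lemma}\label{lem:flop}
Let $\CF$ and $\CG$ be vector bundles of $\alpha$-type $a$.
\begin{itemize}
\item[(i)] Locally over $Y_\alpha$, $\CF$ is a sum of bundles $\CO(j\varpi_\alpha)$ with $|j-a|<1$.
\item[(ii)] If $0\leqq a\leqq1$, then $\Xi_\alpha\CF\cong Lf_\alpha^*Rf_{\alpha*}\CF$ is a vector bundle of $\alpha$-type $0$, and \eqref{eq:seq} for $\beta=\alpha$ is an exact sequence of vector bundles on $X$.
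\item[(iii)] We have $s_\alpha\CO(\nu)\cong\CO(s_\alpha\nu)$ for $\nu\in\Lambda$. The sheaf $s_\alpha\CF$ is a vector bundle of $\alpha$-type $-a$, and
\[
\RHom(\CF,\CG)\cong\RHom(s_\alpha\CF,s_\alpha\CG)\quad\text{over }\CO(S).
\]
\item[(iv)] In any exact sequence $0\to\CG\to\CG'\to\CF\to0$ the middle term has $\alpha$-type $a$. The sequence stays exact on $X$ when $s_\alpha$ is applied.
\end{itemize}
\end{lemma}
\begin{proof}
Write $f=f_\alpha$.

(i) It suffices to work near a closed point $y\in Y_\alpha$. If the fiber over $y$ is finite, every vector bundle is trivial over a neighborhood of $y$. Let the fiber be a line $\Pi$. Choose a sum $\CF'$ of bundles $\CO(j\varpi_\alpha)$ with $\CF'|_\Pi\cong\CF|_\Pi$, and set $\CH=\CHom(\CF',\CF)$. Then $H^1(\Pi,\CH)=0$, so $R^1f_*\CH$ vanishes near $y$. Near $y$ the sheaf $\Gm_y\CH$ is a quotient of a sum of copies of $\CH$, so its $R^1f_*$ vanishes too. Hence the isomorphism on $\Pi$ lifts to a map $\CF'\to\CF$. By properness this map is invertible over a neighborhood of $y$.

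(ii) By (i) and \eqref{eq:Koszul}, $Rf_*\CF$ is a vector bundle. Its pull-back is reflexive, and so equals $\Xi_\alpha\CF$. The counit is surjective, because $\CO$ and $\CO(\varpi_\alpha)$ are relatively globally generated. Its kernel is a vector bundle which agrees with $s_\alpha\CF$ on $X^\circ$, hence on $X$.

(iii) If $\langle\nu,\alpha^\vee\rangle=0$, then $\CO(\nu)$ comes from $Y_\alpha$ and is fixed by $s_\alpha$. The bundle $f_*\CO(\varpi_\alpha)$ is the pull-back of the corresponding direct image on the partial flag manifold. So $\det\Xi_\alpha\CO(\varpi_\alpha)\cong\CO(\varpi_\alpha+s_\alpha\varpi_\alpha)$, and (ii) gives $s_\alpha\CO(\varpi_\alpha)\cong\CO(s_\alpha\varpi_\alpha)$. This proves the first claim.

The operation $s_\alpha$ is local over $Y_\alpha$, so the second claim follows from (i). By (i) and \eqref{eq:Koszul}, $Rf_*\CHom(\CF,\CG)$ and $Rf_*\CHom(s_\alpha\CF,s_\alpha\CG)$ are vector bundles. They agree on $Y_\alpha^\circ$, hence on $Y_\alpha$. This gives the last claim.

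(iv) Since $R^1f_*\CHom(\CF,\CG)=0$, the sequence splits locally over $Y_\alpha$.
\end{proof}

Let $\tW_a=W\ltimes\Lambda$ act on $\Lambda_\BR=\BR\otimes\Lambda$, and write $\tau_\nu$ for the translation by $\nu$. Setting $\tau_\nu\CF=\CO(\nu)\otimes\CF$, we get an action of $\tW_a$ on the isomorphism classes of reflexive sheaves.

\begin{definition}
Let $\mu\in\Lambda_\BR$. A reflexive sheaf $\CF$ is \emph{$\mu$-balanced} if, for every $w\in W$, the sheaf $w\CF$ is a vector bundle and has $\alpha$-type $\langle w\mu,\alpha^\vee\rangle$ for every simple root $\alpha$. We denote the category of these sheaves by $\Bal(\mu)$.
\end{definition}

This category is closed under direct sums and summands. It depends only on the facet $F$ containing $\mu$, and we also write it as $\Bal(F)$. We have $\Bal(F)\subset\Bal(F')$ if $F\subset\overline{F'}$. Moreover $\CO(\nu)\in\Bal(\nu)$ for $\nu\in\Lambda$, and $y\Bal(\mu)=\Bal(y\mu)$ for $y\in\tW_a$. Lemma \ref{lem:flop}(iii) gives
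\begin{equation}\label{eq:inv}
\RHom(\CF,\CG)\cong\RHom(y\CF,y\CG)\qquad(\CF,\CG\in\Bal(\mu),\ y\in\tW_a).
\end{equation}

\subsection{Wall crossing}
Let $\GH$ be the hyperplane $\langle\,\cdot\,,\beta^\vee\rangle=j$, with $\beta\in\Delta^+$ and $j\in\BZ$. Let $s_\GH$ be the reflection in it. We say that an alcove lies above $\GH$ if $\beta^\vee>j$ on it. Choose $\nu\in\GH\cap\Lambda$ and set $\Xi_\GH=\tau_\nu\Xi_\beta\tau_{-\nu}$.

If $\langle\nu',\beta^\vee\rangle=0$, then $\CO(\nu')$ descends to $X^\circ/s_\beta$, as one sees by conjugating $\beta$ to a simple root. So $\Xi_\GH$ does not depend on $\nu$, up to isomorphism, and $y\Xi_\GH\cong\Xi_{y\GH}y$ for $y\in\tW_a$.

\begin{proposition}\label{prop:wall}
Let $A$ be an alcove, $\GH$ one of its walls, and $\CF,\CG\in\Bal(A)$.
\begin{itemize}
\item[(i)] $\Xi_\GH\CF\in\Bal(A)$.
\item[(ii)] If $A$ lies above $\GH$, there is an exact sequence
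\[
0\to s_\GH\CF\to\Xi_\GH\CF\to\CF\to0
\]
on $X$. If $A$ lies below $\GH$, there is one with the outer terms interchanged.
\item[(iii)] $\RHom(\Xi_\GH\CF,\CG)\cong\RHom(\CF,\Xi_\GH\CG)$ over $\CO(S)$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $F$ be the codimension one face of $A$ in $\GH$. We prove (ii), together with the stronger form $\Xi_\GH\CF\in\Bal(F)$ of (i). After a translation we may assume that $\GH$ is given by $\beta^\vee=0$. Replacing $(A,\CF)$ by $(s_\beta A,s_\beta\CF)$ if necessary, we may assume that $A$ lies above $\GH$. Set $W^+=\{w\in W\mid w\beta>0\}$. We claim that for $w\in W^+$ the transform
\begin{equation}\label{eq:wseq}
0\to ws_\beta\CF\to w\Xi_\beta\CF\to w\CF\to0
\end{equation}
of \eqref{eq:seq} is an exact sequence of vector bundles on $X$.

Suppose that $w\beta=\alpha$ is simple; such a $w$ exists. Then $0<\alpha^\vee<1$ on $wA$. Lemma \ref{lem:flop}(ii), applied to $w\CF$, proves the claim for $w$. It also shows that the middle term has $\alpha$-type $0$.

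Now suppose that the claim holds for some $w\in W^+$, and let $\alpha\ne w\beta$ be simple. The alcoves $wA$ and $ws_\beta A$ are separated only by $w\GH$. So the values of $\alpha^\vee$ on $wA$, $ws_\beta A$ and $wF$ lie in one interval $(j,j+1)$. The outer terms of \eqref{eq:wseq} therefore both have $\alpha$-type $j+\frac12$. By Lemma \ref{lem:flop}(iv) so does the middle term, and the claim holds for $s_\alpha w$.

The chambers in a half-space are connected by galleries inside it. Hence the claim holds on all of $W^+$. The case $w=1$ is (ii). We have also seen that, for $w\in W^+$, the bundle $w\Xi_\beta\CF$ has the types prescribed by $wF$. For $w\notin W^+$ we have $ws_\beta\in W^+$, $ws_\beta F=wF$ and $ws_\beta\Xi_\beta\CF\cong w\Xi_\beta\CF$. Thus $\Xi_\beta\CF\in\Bal(F)$.

For (iii), by (i) and \eqref{eq:inv} we may assume that $\GH$ is given by $\alpha^\vee=0$ with $\alpha$ simple, and that $A$ lies above it. Then $\Xi_\GH$ agrees on $\Bal(A)$ with the self-adjoint functor $Lf_\alpha^*Rf_{\alpha*}$.
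\end{proof}

\subsection{Tilting property}
Let $A_0$ be the fundamental alcove, defined by $0<\beta^\vee<1$ for all $\beta\in\Delta^+$.

\begin{lemma}\label{lem:van}
For $\CF\in\Bal(A_0)$ the complex $M=R\pi_*\CF$ is a free $\CO(S)$-module placed in degree $0$.
\end{lemma}
\begin{proof}
Take a reduced expression $w_0=s_{\alpha_1}\cdots s_{\alpha_N}$, and set $\CG=\Xi_{\alpha_1}\cdots\Xi_{\alpha_N}\CF$. By Proposition \ref{prop:wall}(i), $\CG$ and all the intermediate sheaves lie in $\Bal(A_0)$. We show that $L\pi^*M$ is a direct summand of the vector bundle $\CG$. Restricting to a closed point of $X$ then shows that $M\otimes^L_{\CO(S)}\BC$ lies in degree $0$, which proves the lemma.

Let $\CF'\in\Bal(A_0)$ and let $\alpha$ be simple. By Lemma \ref{lem:flop}(ii) and \eqref{eq:push},
\[
Rf_{\alpha*}\Xi_\alpha\CF'=\sR\otimes_{\sR^{s_\alpha}}Rf_{\alpha*}\CF' .
\]
The inclusion $\sR^{s_\alpha}\subset\sR$ and the Demazure operator $\partial_\alpha:\sR\to\sR^{s_\alpha}$ therefore give maps
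\[
R\pi_*\CF'\xrightarrow{u_\alpha}R\pi_*\Xi_\alpha\CF'\xrightarrow{v_\alpha}R\pi_*\CF'
\]
with $v_\alpha\circ\varphi\circ u_\alpha=\partial_\alpha(\varphi)$ for $\varphi\in\sR$. Composing them, we get $u:M\to R\pi_*\CG$ and $v:R\pi_*\CG\to M$ such that
\[
v\circ\varphi\circ u=\partial_{\alpha_N}\cdots\partial_{\alpha_1}(\varphi)=\partial_{w_0}(\varphi)\qquad(\varphi\in\sR).
\]
By adjunction, $u$ and $v$ give maps $L\pi^*M\to\CG\to\pi^!M$. Their composite is adjoint to
\[
\partial_{w_0}\otimes1:\ R\pi_*L\pi^*M=\sR\otimes_{\sR^W}M\longrightarrow M .
\]
Now $\partial_{w_0}$ freely generates the $\sR$-module $\Hom_{\sR^W}(\sR,\sR^W)$. So it gives a generator of the module $\Gamma(X,\pi^!\CO_S)$ over $\Gamma(X,\CO_X)$. Since $\pi^!\CO_S$ is a trivial line bundle, this generator is an isomorphism $\CO_X\to\pi^!\CO_S$. Our composite is this isomorphism tensored with $L\pi^*M$, so it is invertible.
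\end{proof}

\begin{theorem}\label{thm:tilting}
Let $A$ be an alcove. Then $\Bal(A)=\add\CE$ for a tilting generator $\CE$ of $D^b(\modu(\CO_X))$. For $\CF,\CG\in\Bal(A)$ the complex $\RHom(\CF,\CG)$ is a free $\CO(S)$-module in degree $0$.
\end{theorem}
\begin{proof}
Let $\BS(A)\subset\Bal(A)$ consist of the finite sums of bundles
\[
\Xi_{\GH_1}\cdots\Xi_{\GH_j}\CO(\nu),
\]
where $\nu\in\Lambda\cap\overline A$ and $\GH_1,\dots,\GH_j$ are walls of $A$. For such a $\nu$ there is $y\in\tW_a$ with $y\nu=0$ and $yA=A_0$. Let $\CF\in\BS(A)$ and $\CG\in\Bal(A)$. By Proposition \ref{prop:wall}, \eqref{eq:inv} and Lemma \ref{lem:van}, $\RHom(\CF,\CG)$ is a free module in degree $0$. By Grothendieck duality so is $\RHom(\CG,\CF)$.

For a wall $\GH$ of $A$ we have $\BS(s_\GH A)=s_\GH\BS(A)$. By Proposition \ref{prop:wall}(ii) this lies in the thick subcategory generated by $\BS(A)$. That subcategory is therefore independent of $A$, and so contains every $\CO(\nu)$. Since $X$ is regular and is closed in $\CB\times S$, finitely many of the $\CO(\nu)$ generate $D^b(\modu(\CO_X))$. Hence some $\CE\in\BS(A)$ is a tilting generator.

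The functor $\RHom(\CE,-)$ is then an equivalence onto $D^b(\modu(T))$, where $T=\End(\CE)^{\rm op}$ has finite global dimension. By the first paragraph it takes $\CG\in\Bal(A)$ to a module $M$ with $\Ext_T^{>0}(M,T)=0$. So $M$ is projective, and $\CG\in\add\CE$.
\end{proof}

\subsection{Exotic $t$-structure}\label{ss:exotic}
We recall the definitions of \cite[1.3.2, 1.5.1]{BM} in the form given in \cite[Section 9.2]{T}. Let $l$ be the length function on $\tW_a$ defined by $A_0$, and let $\Omega$ be the stabilizer of $A_0$. There are autoequivalences $\BJ_y$ $(y\in\tW_a)$ of $D^b(\modu(\CO_X))$ such that $\BJ_{yy'}\cong\BJ_y\BJ_{y'}$ whenever lengths add. For dominant $\nu$ we have $\BJ_{\tau_\nu}=\CO(\nu)\otimes-$. For a simple root $\alpha$ the adjunction maps give distinguished triangles
\begin{equation}\label{eq:tri}
\BJ_{s_\alpha}^{-1}\to Lf_\alpha^*Rf_{\alpha*}\to{\rm Id},\qquad
{\rm Id}\to Lf_\alpha^*Rf_{\alpha*}\to\BJ_{s_\alpha}
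\end{equation}
(see \cite[Section 2]{BM}, \cite{Ri}). The exotic $t$-structure is given by
\begin{align*}
D^{\leqq0}_{\rm ex}&=\{\CS\mid R\pi_*(\BJ\CS)\in D^{\leqq0}\text{ for all }\BJ\},\\
D^{\geqq0}_{\rm ex}&=\{\CS\mid R\pi_*(\BJ^{-1}\CS)\in D^{\geqq0}\text{ for all }\BJ\},
\end{align*}
where $\BJ$ runs over the products of the functors $\BJ_y$. Its heart is $\modu^{\rm ex}(\CO_X)$.

\begin{theorem}\label{thm:exotic}
The projective objects of $\modu^{\rm ex}(\CO_X)$ are exactly the objects of $\Bal(A_0)$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:tilting} there is a $t$-structure $(D_{\rm bal}^{\leqq0},D_{\rm bal}^{\geqq0})$ whose heart has $\Bal(A_0)$ as its category of projectives. Since $\CO\in\Bal(A_0)$, the functor $R\pi_*$ is exact for it.

We claim that every $\BJ_y$ is right exact for this $t$-structure. Granting this, every $\BJ_y^{-1}$ is left exact. So $D^{\leqq0}_{\rm bal}\subset D^{\leqq0}_{\rm ex}$ and $D^{\geqq0}_{\rm bal}\subset D^{\geqq0}_{\rm ex}$, and the two $t$-structures coincide.

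It suffices to show $\BJ_y\CF\in D^{\leqq0}_{\rm bal}$ for $\CF\in\Bal(A_0)$, when $y$ lies in $\Omega$ or is the reflection in a wall of $A_0$. For $y=s_\alpha$ this follows from the second triangle in \eqref{eq:tri}, since $\Xi_\alpha\CF\in\Bal(A_0)$.

In the other cases write $y=\tau_\nu w^{-1}$ with $w\in W$. Then $\nu=y(0)$ is dominant and $l(\tau_\nu)=l(y)+l(w)$, so $\BJ_y\cong\CO(\nu)\otimes\BJ_w^{-1}$. Take a reduced expression $w=s_{\alpha_1}\cdots s_{\alpha_m}$. On $s_{\alpha_{j-1}}\cdots s_{\alpha_1}A_0$ we have $0<\alpha_j^\vee<1$. So the first triangle in \eqref{eq:tri} and Lemma \ref{lem:flop}(ii), used $m$ times, give $\BJ_w^{-1}\CF\cong w^{-1}\CF$. Hence $\BJ_y\CF\cong y\CF$.

If $y\in\Omega$, this lies in $\Bal(A_0)$. If $y=s_\GH$, then $A_0$ lies below $\GH$. By Proposition \ref{prop:wall}, $y\CF$ is the cone of a map $\CF\to\Xi_\GH\CF$ in $\Bal(A_0)$.
\end{proof}

\begin{remark}
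If the braid group is made to act on the right, one obtains $\Bal(-A_0)$ instead. The operation $w_0$ is an $\CO(S)$-linear equivalence between the two categories. So this choice of convention affects only the sign of $\mu$ in our statements.
\end{remark}

\section{Equivalence of abelian categories}
We return to the notation of Section \ref{ss:data}, and set $r=\ell^N$.

\subsection{Reduction to the centralizer}\label{ss:local}
Write $\eta(k)=ghxg^{-1}$. Set $e=\log x$ and $\Gq=\bigoplus_{\beta\in\Delta\setminus\dot\Delta}\Gg_\beta$. Since $\Ad(hx)-1$ is invertible on $\Gq$, the map
\[
(b,a)\mapsto g\exp(b)\,h\exp(a)\exp(-b)g^{-1}
\]
identifies the completion of $\Gq\times\dot\Gg$ at $(0,e)$ with $S$. This defines $X$, and Section 4 applies to it. Let $\vartheta:X\to\Gh$ be the canonical map.

Let $y\in W$ satisfy $y\dot\Delta^+\subset\Delta^+$. Then $B_y=y^{-1}By$ meets $\dot G$ in $\dot B$, so its $\dot G$-orbit is a closed copy of $\dot\CB$ in $\CB$. Define $\iota_{t,y}:X\to\CV$ by sending the point $(\Ad(\dot g)\dot B,s)$, with $s=(b,a)\in S$, to
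\[
\bigl(\Ad(g\exp(b)\dot g)B_y,\ s,\ y(t\exp(\vartheta/\ell))\bigr).
\]

\begin{lemma}\label{lem:local}
The map $\iota_{t,y}$ identifies $X$ with the base change of $\CV$ to the completed local ring of $\CY$ at $(k,yt)$. The inverse image of $\CV^\circ$ is $X^\circ$.
\end{lemma}
\begin{proof}
The base change is an open and closed subscheme $X'$ of $\widetilde G\times_GS$. Its closed points are the Borel subgroups containing $\eta(k)$ in which $\eta(k)$ has image $y(h)$. Up to conjugation by $g$, these are the $\dot G$-conjugates of $B_y$ containing $x$. So $X\to X'$ is an inclusion of closed subschemes of $\CB\times S$ which is bijective on closed points. Both schemes are regular of dimension $\dim S$ at these points, hence $X=X'$.

As $y$ varies, the schemes $X'$ exhaust $\widetilde G\times_GS$. An element is regular exactly when its fiber is finite. This gives the second claim.
\end{proof}

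Set $\wD_t=\iota_{t,y}^*\DD$. On $X^\circ$ it is the pull-back of $U$ under the map $(s,[t\exp(\vartheta/\ell)])$ to $\CX$. Hence it does not depend on $y$, and
\begin{equation}\label{eq:wD}
w\wD_t\cong\wD_{wt}\qquad(w\in\dot W).
\end{equation}
By a theorem of Steinberg, $W_t$ is generated by the reflections $s_\beta$ with $\theta_\beta(t)=1$. These $\beta$ are the roots in $\dot\Delta$ with $\langle\mu,\beta^\vee\rangle\in\BZ$. So $t$ is regular if and only if $\mu\in A_0$. By \eqref{eq:H0} and flat base change,
\begin{equation}\label{eq:Gamma}
\Gamma(X,\wD_t)=\wU^k_t=\sR\otimes_{\sR^{W_t}}\wU^k_{[t]} .
\end{equation}

Let $\alpha$ be a simple root of $\dot\Delta$. It need not be simple in $\Delta$. However, the dominant chamber of $\dot\Delta$ contains a chamber of $\Delta$ having $\alpha^\perp$ as a wall. So we can choose $y$ as above with $y\alpha$ simple in $\Delta$. Then $\iota_{t,y}$ takes lines of type $\alpha$ to lines of type $y\alpha$, and $\theta_{y\alpha}(yt)=\theta_\alpha(t)$. Proposition \ref{prop:line} now gives the following.

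\begin{lemma}\label{lem:dotline}
Let $\Pi\subset X$ be a line of type $\alpha$. Then $\wD_t|_\Pi$ is the endomorphism algebra of a sum of line bundles whose degrees differ by at most one and have sum $\equiv-r\langle\mu,\alpha^\vee\rangle$ modulo $r$. The same holds with $(wt,w\mu)$ in place of $(t,\mu)$, for $w\in\dot W$.
\end{lemma}

\subsection{Splitting bundle}
An Azumaya algebra of rank $r^2$ is a $PGL_r$-bundle. It has characteristic classes $\delta\in H^2(-,\BZ/r)$ and $\kappa\in H^*(-,\BQ)$. For $\CEnd(\CK)$ they are
\[
\delta=c_1(\CK)\bmod r,\qquad \kappa=\ch(\CK)\exp(-c_1(\CK)/r).
\]
Note that $r\mu\in\dot\Lambda$.

\begin{lemma}\label{lem:top}
The restriction of $\wD_t$ to $\dot\CB^x$ has $\delta=c_1(\CO(-r\mu))\bmod r$ and $\kappa=r$.
\end{lemma}
\begin{proof}
First let $g=x=1$, so that $\dot\CB^x=\dot\CB$. A class in $H^2(\dot\CB,\BZ/r)$ is determined by its values on the lines of simple type. So the formula for $\delta$ follows from Lemma \ref{lem:dotline}.

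For $\kappa$ we use the $H$-equivariance of $\DD$. At a point $(B',k',t')\in\CV$ with $B'\supset H$ and $\eta(k')\in H$, the action on the fiber of $\DD$ is a homomorphism $H\to PGL_r$. Its conjugacy class is locally constant on the set of such points. We can move the point within this set until $\eta(k')$ is regular. The fiber is then $U^{k'}_{[t']}$, which is the endomorphism algebra of a baby Verma module. The weights of that module are those of the monomials $\prod_\beta f_\beta^{a_\beta}$ with $0\leqq a_\beta<\ell$. So the conjugacy class is the same at all these points.

The equivariant class $\kappa$ on $\dot\CB$ therefore has the same restriction to all fixed points. Restriction to the fixed points is injective, so this class comes from the equivariant cohomology of a point. Hence the ordinary class is $r$.

Next let $g=1$ and let $x$ be arbitrary. Let $\dot B_u$ be the unipotent radical of $\dot B$. Since $h\dot B_u$ is simply connected, it lifts to $K$ through $k$. This gives an embedding into $\CV$ of
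\[
Z=\{(\dot B',u)\in\dot\CB\times\dot B_u\mid u\in\dot B'\},
\]
with last coordinate $t$. The map $Z\to\dot B_u$ is proper, and is equivariant for a cocharacter contracting $\dot B_u$ to $1$. So restriction from $Z$ to the fiber $\dot\CB$ over $1$ is an isomorphism on cohomology. The two formulas thus hold on $Z$, hence on its fiber $\dot\CB^x$.

Finally, the variety $\{(g',k')\in G\times K\mid\eta(k')=g'hxg'^{-1}\}$ is finite \'etale over an open neighborhood of $1$ in $G$. Each of its components contains a point with $g'=1$. The embeddings $\dot\CB^x\to\CV$ given by the points of one component are homotopic. This settles the general case.
\end{proof}

By proper base change, $H^2_{\text{\'et}}(X,\BZ/r)=H^2(\dot\CB^x,\BZ/r)$. So on $X$ the class $\delta$ of $\wD_t$ is the Kummer class of $\CO(-r\mu)$. Hence $\wD_t$ is split, and the determinant of a splitting bundle differs from $\CO(-r\mu)$ by an $r$-th power. After a twist we get
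\begin{equation}\label{eq:split}
\wD_t\cong\CEnd(\CK),\qquad\det\CK\cong\CO(-r\mu).
\end{equation}
Set $\CQ=\CK^\vee$. By \eqref{eq:Gamma} we have $\wU^k_t=\End(\CQ)^{\rm op}$.

\begin{proposition}\label{prop:bal}
$\CQ\in\Bal(\mu)$.
\end{proposition}
\begin{proof}
Suppose that $w\CQ$ is a vector bundle, as it is for $w=1$. By \eqref{eq:wD} its dual is a splitting bundle of $\wD_{wt}$. By Lemma \ref{lem:dotline} its degrees on a line of type $\alpha$ differ by at most one. Their mean is $\langle w\mu,\alpha^\vee\rangle$, because $\det(w\CQ)\cong\CO(rw\mu)$. So $w\CQ$ has $\alpha$-type $\langle w\mu,\alpha^\vee\rangle$. By Lemma \ref{lem:flop}(iii), $s_\alpha w\CQ$ is again a vector bundle. We conclude by induction on the length of $w$.
\end{proof}

\subsection{Projective modules}
\begin{proposition}\label{prop:gen}
$\Bal(\mu)=\add\CQ$.
\end{proposition}
\begin{proof}
Write $T=\wU^k_t$ and $T_0=\wU^k_{[t]}$. For $\CG\in\Bal(\mu)$ consider the $T$-module
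\[
P(\CG)=\Hom(\CQ,\CG)=\Gamma(X,\CK\otimes\CG).
\]
It is free over $\CO(S)$ by Theorem \ref{thm:tilting}. Over $S^\circ$ the map $\pi$ is finite and $P$ is a Morita equivalence. Since morphisms extend from the regular loci, $P$ is fully faithful. So it suffices to prove that $M=P(\CG)$ is projective over $T$. We do this in three steps.

\emph{Step 1: $M$ is projective over $T_0$.} By (Q5), $T_0$ has finite global dimension. Grothendieck duality gives $T\cong\Hom_{\CO(S)}(T,\CO(S))$ as bimodules, and $T$ is free over $T_0$. So the left module $T_0$ lies in $\add\Hom_{\CO(S)}(T_0,\CO(S))$. For $j>0$ we have
\[
\Ext^j_{T_0}\bigl(M,\Hom_{\CO(S)}(T_0,\CO(S))\bigr)=\Ext^j_{\CO(S)}(M,\CO(S))=0 .
\]
Hence $\Ext^{>0}_{T_0}(M,T_0)=0$, and $M$ is projective over $T_0$. If $t$ is regular, the proof is complete.

\emph{Step 2: $\Ext^1_T(M,P(\CG'))=0$ for $\CG'\in\Bal(\mu)$.} Over $S^\circ$ an extension has its class in
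\[
H^1(X^\circ,\CHom(\CG,\CG'))=H^1(S^\circ,\pi_*\CHom(\CG,\CG')).
\]
This group vanishes, because the last sheaf is free and $S\setminus S^\circ$ has codimension $\geqq3$. All three modules in the extension are free over $\CO(S)$, so a splitting over $S^\circ$ extends to $S$.

\emph{Step 3.} For $w\in W_t$ let $M^w$ be $M$ with the action of $\sR$ twisted by $w$. It corresponds to the $\wD_t$-module $w\CK\otimes w\CG$. By \eqref{eq:wD}, $w\CK$ is a splitting bundle of $\wD_t$. So $w\CK\cong\CK\otimes\CN$ for a line bundle $\CN$. We have $\mu-w\mu\in\dot\Lambda$, and determinants show that $\CN$ differs from $\CO(\mu-w\mu)$ by a torsion line bundle. Torsion line bundles and their transforms have degree $0$ on all lines. Hence $\CN\otimes w\CG\in\Bal(\mu)$ and $M^w\cong P(\CN\otimes w\CG)$.

The kernel of the multiplication $\sR\otimes_{\sR^{W_t}}\sR\to\sR$ has a filtration whose quotients are the graph bimodules of the elements $w\ne1$ of $W_t$ (see \cite{So}). So the kernel of
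\[
T\otimes_{T_0}M=\sR\otimes_{\sR^{W_t}}M\longrightarrow M
\]
is an iterated extension of modules $M^w$. By Step 2 this surjection splits. By Step 1 its source is projective over $T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:bal} we have $\CQ\in\Bal(\mu)\subset\Bal(A_0)$. By Theorem \ref{thm:exotic}, $\CQ$ is a direct sum of bundles $\CE_\sigma$. The multiplicity of $\CE_\sigma$ is
\[
\dim\Hom(\CQ,\CL_\sigma)=\chi(X,\CK\otimes\CL_\sigma).
\]
The cohomology sheaves of $\CL_\sigma$ are supported on $\dot\CB^x$. There we have $\ch(\CK)=r\exp(-\mu)$, by Lemma \ref{lem:top} and \eqref{eq:split}. The Riemann--Roch theorem for the projective scheme $\dot\CB^x$ gives $\chi(X,\CK\otimes\CL_\sigma)=r\,d_\sigma(\mu)$. Since $\wU^k_t=\End(\CQ)^{\rm op}$, we obtain the isomorphism in (i). The fiber of $\wU^k_t$ at $(k,t)$ is $U^k_{[t]}$, so the two algebras have the same irreducible modules. This proves (i).

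Proposition \ref{prop:gen} now gives
\[
\Theta_\mu=\{\sigma\in\Theta\mid\CE_\sigma\in\Bal(\mu)\},
\]
which proves (ii). If $t$ is regular, then $\mu\in A_0$ and $\CQ$ is a projective generator of $\modu^{\rm ex}(\CO_X)$. The equivalence in (iii) is $\CS\mapsto R\Gamma(X,\CK\otimes\CS)$. \qed

\begin{proof}[Proof of Corollary \ref{cor:Jordan}]
The schemes $X$ for $(U,k,t)$ and for $(U',k',t')$ differ only by adjoining formal variables. By the construction in Theorem \ref{thm:tilting}, the bundles $\CE_\sigma$ on the first are the pull-backs of those on the second. The polynomials $d_\sigma$ and the weight $\mu$ are the same for both. So the multiplicities in Theorem \ref{thm:main}(i) differ by the factor $\ell^{N-\dot N}$. Now reduce modulo the maximal ideal of $\Gamma(X,\CO_X)$.
\end{proof}

\subsection{Equivalence of derived categories}
Let $\CV_t$ be the fiber of the smooth morphism $\CV\to H$ over $t$, and set $\DD_t=\DD|_{\CV_t}$.

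\begin{corollary}\label{cor:loc}
We have $R\Gamma(\CV,\DD)=\tU$, and $R\Gamma(\CV_t,\DD_t)=U_{[t]}$ for every $t\in H$. If $t$ is regular, then
\[
R\Gamma:D^b(\modu(\DD_t))\to D^b(\modu(U_{[t]}))
\]
is an equivalence. So is the corresponding functor from $\DD$-modules supported on $\CV_t$ to $U$-modules with generalized central character $[t]$.
\end{corollary}
\begin{proof}
The proofs of Propositions \ref{prop:bal} and \ref{prop:gen} did not use the normalization $\mu\in\overline{A_0}$. So they apply at every point of $\CY$. By Theorem \ref{thm:tilting}, the completion of $H^j(\CV,\DD)$ at each point of $\CY$ vanishes for $j>0$. With \eqref{eq:H0} this gives the first formula. By base change, $R\Gamma(\CV_t,\DD_t)=\tU\otimes^L_{\CO(H)}\BC_t$. The left side lies in degrees $\geqq0$ and the right side in degrees $\leqq0$. This gives the second formula.

Let $t$ be regular. Then $\CQ$ is a generator on $X$ for every $k$ with $(k,t)\in\CY$. So a complex of quasi-coherent $\DD_t$-modules with $R\Gamma=0$ vanishes on each $X$, and hence vanishes. Thus $\DD_t$ is a tilting generator of the derived category of $\DD_t$-modules. The variety $\CV_t$ is smooth and projective over an affine variety, so tilting theory gives the equivalence. The same argument applies to $\DD$ over the affine open set of regular elements of $H$. Imposing the support condition gives the last claim.
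\end{proof}

\begin{remark}\label{rem:T}
Suppose that $\ell$ is prime to the order of the center of $G$. Tanisaki's sheaf ${}^\sharp\mathfrak D$ of quantum differential operators lives on $\CV$, after reparametrizing $H$ by $w_0$ and the $\rho$-shift. It is locally generated by $\ell^{2N}$ sections. It receives a homomorphism from $U\otimes_{Z(U)}\CO_\CV$ which is invertible on a dense open set (\cite[Section 6]{T1}, \cite[Section 6.5]{T}). So it is locally free of rank $\ell^{2N}$. By (Q3) the homomorphism is then invertible on $\CV^\circ$, and hence ${}^\sharp\mathfrak D\cong\DD$. Therefore Corollary \ref{cor:loc} proves \cite[Conjecture 4.2]{T} for these roots of unity.
\end{remark}

\section{Lusztig's conjecture}
We keep the assumptions of Section \ref{ss:mult}, and take $g=1$.

\subsection{Torus action}
The torus $C$ fixes $k$, and its Lie algebra $\Gc$ acts on $\wU^k_t$ and $\wD_t$ by derivations. By (Q1) the induced action on $X$ is $\ell$ times the action by conjugation. We let $\Gc$ act on $\CE_\sigma$ and on $\det\CK\cong\CO(-r\mu)$ by $\ell$ times the natural action.

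A derivation of $\CEnd(\CK)$ is locally the commutator with a first order operator on $\CK$. This operator is unique up to adding a function. It is therefore determined by prescribing the operator it induces on $\det\CK$. In this way we get an action of $\Gc$ on $\CK$ compatible with that on $\wD_t$. The operators commute, by the same uniqueness.

Let $\Gm$ be the maximal ideal of $\CO(S)$. Set
\[
\overline T=\wU^k_t/\Gm\wU^k_t,\qquad
\overline E_\sigma=\Gamma(X,\CK\otimes\CE_\sigma)\otimes_{\CO(S)}\BC\qquad(\sigma\in\Theta_\mu).
\]
Then $\overline T$ is a finite-dimensional $\Lambda_C$-graded algebra, and $\overline E_\sigma$ is the projective cover of $L_\sigma$ over it. The generalized eigenspaces of $\Gc$ give $\overline E_\sigma$ a compatible grading by $\Gc^*$. The isomorphism
\begin{equation}\label{eq:grHom}
\Hom_{\overline T}(\overline E_\tau,\overline E_\sigma)\cong\Hom(\CE_\tau,\CE_\sigma)\otimes_{\CO(S)}\BC
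\end{equation}
is $\Gc$-equivariant. So the left side is concentrated in degrees from $\ell\Lambda_C$, and has dimension $n^\gamma_{\tau,\sigma}$ in degree $\ell\gamma$.

Since $\overline E_\sigma$ is indecomposable, its degrees lie in one coset of $\Lambda_C$. Since \eqref{eq:grHom} is non-zero, this coset does not depend on $\sigma$. After changing the action on $\CK$ by a character of $\Gc$, all the $\overline E_\sigma$ are $\Lambda_C$-graded. We give $L_\sigma$ the quotient grading.

\subsection{Proof of Theorem \ref{thm:mult}}
The multiplicity of $L_\tau\langle\gamma\rangle$ in $\overline E_\sigma$ is the dimension of the degree $\gamma$ part of \eqref{eq:grHom}. Hence
\[
[\overline E_\sigma]=\sum_{\tau\in\Theta_\mu}\sum_{\gamma\in\Lambda_C}n^\gamma_{\tau,\sigma}[L_\tau\langle\ell\gamma\rangle].
\]
The algebra $\wU^k_{[t]}/\Gm\wU^k_{[t]}$ is the direct factor of $U^k$ belonging to $[t]$. By \eqref{eq:Gamma}, $\sR\otimes_{\sR^{W_t}}E_\sigma$ is a graded projective $\overline T$-module with head $L_\sigma$. So it is isomorphic to $\overline E_\sigma$. The ring $\sR$ lies in degree $0$ and is free of rank $|W_t|$ over $\sR^{W_t}$. Therefore $[\overline E_\sigma]=|W_t|\,[E_\sigma]$, and the theorem follows. \qed

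\begin{remark}
The module $\Hom(\CE_\tau,\CE_\sigma)$ is free, and $\pi$ has degree $|\dot W|$. So, forgetting the gradings, we get
\[
[E_\sigma:L_\tau]=[\dot W:W_t]\,\rk\CE_\sigma\,\rk\CE_\tau .
\]
In particular every $L_\tau$ occurs in every $E_\sigma$. In \cite[Section 8.2]{T} graded modules are required to satisfy a compatibility condition with the action of the $k_\lambda$. This condition selects a direct summand of the graded category which is stable under shifts by $\ell\Lambda_C$. After one common shift all our $L_\sigma$ lie in that summand. Thus, under (p), (u) and (r), Theorem \ref{thm:mult} recovers \cite[Theorem 10.4]{T}.
\end{remark}

\end{document}
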